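\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,parskip,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_{(2)}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\git}{/\!\!/}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
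\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Stable irrationality of rank two moduli spaces\\ of vector bundles in genus at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a very general complex curve of any genus $g\geq 5$, we prove that the moduli space of semistable rank two bundles with trivial determinant has no decomposition of the diagonal. Hence it is not stably rational. The obstruction compares two degenerations of an elliptic curve by means of a formal group of height two.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $C$ be a smooth complex projective curve of genus $g\geq 2$, and let $\SU_C(r,\mathcal L)$ be the moduli space of semistable bundles on $C$ of rank $r$ and determinant $\mathcal L$. This variety is unirational. It is rational if $r$ and $\deg\mathcal L$ are coprime, by a theorem of King and Schofield \cite{KS} which completed work of Tyurin and Newstead \cite{Newstead}.

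The first non-coprime case is $\SU_C(2,\cO)$. Narasimhan and Ramanan showed in 1969 that it is $\PP^3$ when $g=2$; see \cite{NR}. For $g\geq3$ it is singular along the Kummer variety of $C$, and its rationality is a classical problem. The Artin--Mumford invariant gives no information, because the Brauer group of a desingularization is zero \cite{BHH}. The main result of this paper solves the problem for a very general curve in every genus other than $3$ and $4$.

\begin{thm}\label{thm:main}
Let $C$ be a very general curve of genus $g\geq5$. Then no smooth projective model of $\SU_C(2,\cO)$ has a decomposition of the diagonal. In particular, $\SU_C(2,\cO)$ is neither stably rational nor retract rational.
\end{thm}

Here \textbf{very general} means that the moduli point of $C$ lies on no proper closed subvariety of $\mathcal M_g$ defined over $\overline\QQ$. Our argument does not decide the cases $g=3,4$; see Remark~\ref{rmk:low}.

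\begin{cor}\label{cor:main}
Let $C$ be a very general curve of genus $g\geq 5$.
\begin{enumerate}[label=\Alph*.]
\item If $\gcd(r,\deg\mathcal L)=2$, then $\SU_C(r,\mathcal L)$ is not stably rational.
\item The moduli space of $\operatorname{SL}_2$-Higgs bundles on $C$ is not stably rational.
\item Every dominant rational map $\PP^{3g-3}\dashrightarrow\SU_C(2,\cO)$ has even degree.
\end{enumerate}
\end{cor}

A degeneration of $C$ to a curve with elliptic tails reduces Theorem~\ref{thm:main} to a statement about a single variety of dimension twelve.

\begin{thm}\label{thm:quotient}
Let $\lambda\in\CC$ be transcendental, and consider the variety
\[
\big\{(t_i,x_i)_{i=1}^5\in(\CC\times\sltwo)^5\ \big|\ x_i^2=t_i(t_i-1)(t_i-\lambda)\big\}.
\]
No smooth projective model $Y$ of its quotient by simultaneous conjugation has a decomposition of the diagonal.
\end{thm}

The strategy is as follows. The degeneration $\lambda\to0$ singles out a class $\kappa_0\in K(Y)[\frac12]$ whose characteristic numbers are integers. The fixed points of the Klein subgroup of $\operatorname{PGL}_2$ define a $2$-adic functional $J$ on the cohomology of $Y$, and the degeneration $\lambda\to1$ shows that $J$ is divisible by $2^5$ on algebraic cobordism classes. A decomposition of the diagonal would let us carry $\kappa_0$ to a tenfold, apply an unstable operation there, and return with a class $c$ such that $J(c)$ is twice a unit. On the other hand, the geometry of $Y$ over its Kummer locus forces $J(16c)$ to have larger valuation than $2^5$.

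\subsection{Notation}
Varieties are complex, and $\lambda$ is a fixed transcendental number. We set $G=\operatorname{PGL}_2$, and $\Gamma\simeq(\ZZ/2)^2$ is the subgroup generated by
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The representation $\sltwo$ of $\Gamma$ is the sum of the three non-trivial characters.

For a smooth projective variety $V$, we write $K(V)$ for the Grothendieck group, $\Omega^*(V)$ for algebraic cobordism \cite{LM}, $MU^*(V)$ for complex cobordism, and $N^*(V)$ for $\CH^*(V)_\QQ$ modulo numerical equivalence. The images of $\xi\in\Omega^i(V)$ in $K(V)$ and in $\CH^i(V)$ are denoted by $\xi^K$ and $\bar\xi$. Chern characters of classes on $V$ take values in $N^*(V)$.

A connected $V$ has a \textbf{decomposition of the diagonal} if $\Delta_V-V\times\{\mathrm{pt}\}$ is rationally equivalent, with integer coefficients, to a cycle which does not dominate the first factor. Equivalently, the generic point equals a complex point in $\CH_0(V_{\CC(V)})$; equivalently, $\CH_0(V_k)=\ZZ$ for all fields $k\supseteq\CC$. This property is a stable birational invariant, and it holds if $V$ is retract rational \cite[\S1]{CTP}.

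\subsection{Outline and relation with other work}
\begin{itemize}
\item In \S\ref{sec:prelim} we collect the tools from cobordism. The essential input is Vishik's description of unstable operations \cite{Vishik}. The series $\eta$ is a quasi-logarithm in the sense of \cite{Katz}, and evaluation at torsion points of a formal group is the idea behind the character theory of \cite{HKR}. Lemma~\ref{lem:W} is a weak form of results of Voisin \cite{Voisin17} and Shen \cite{Shen}.
\item In \S\ref{sec:reduction} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:quotient}. We use the specialization method of Voisin \cite{Voisin15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. As in Schreieder's version \cite{Schreieder}, we specialize only to an open variety.
\item In \S\ref{sec:kummer} we construct $\kappa_0$. The use of degenerating elliptic curves to detect divisibility phenomena goes back to Gabber \cite{Gabber}. See also \cite{BO}, and \cite{AS,Diaz} for Kummer varieties. Those papers exhibit unramified classes or non-algebraic Hodge classes, whereas our obstruction is a characteristic number.
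\item In \S\ref{sec:J} we define $J$ and estimate it. In \S\ref{sec:proof} we prove Theorem~\ref{thm:quotient} and Corollary~\ref{cor:main}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
\subsection{Decomposition of the diagonal}
\begin{lem}\label{lem:W}
Let $Y$ be smooth projective of dimension $n$, with a decomposition of the diagonal. There are a smooth projective $W$ of pure dimension $n-2$, and two $(n-1)$-cycles on $W\times Y$, which induce maps
\[
\CH^i(Y)\xrightarrow{\ \varphi\ }\CH^{i-1}(W)\xrightarrow{\ \psi\ }\CH^i(Y)
\]
with $\psi\varphi=\mathrm{id}$ for $0<i<n$.
\end{lem}
\begin{proof}
We can write $\Delta_Y=Y\times\{\mathrm{pt}\}+(j\times1)_*Z$, where $j\colon D\to Y$ is a morphism from a smooth projective $D$ of pure dimension $n-1$. To obtain $D$, resolve the first projection of each component of the given cycle, and multiply it by a projective space. For $0<i<n$, both $j_*Z^*$ and $Z_*j^*$ are the identity of $\CH^i(Y)$. Hence $\mathrm{id}=Z_*(j^*j_*)Z^*$. The map $j^*j_*$ is induced by an $(n-2)$-cycle on $D\times D$. Take for $W$ the disjoint union of resolutions of its components.
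\end{proof}

\subsection{A formal group of height two}
Let $F$ be the formal group law with logarithm
\[
\log_F(x)=\sum_{i\geq0}2^{-i}x^{4^i}.
\]
It is defined over $\Zl$ and has height two \cite{Haz}. All its monomials have degree $\equiv1\pmod3$.

For a bundle with Chern roots $r_j$, set $\Td=\prod_j r_j/\exp_F(r_j)$, and let $c^F_i$ and $s^F_i$ be the elementary symmetric functions and the power sums of the $\exp_F(r_j)$. These classes extend to $K(V)_\QQ$ and depend only on the Chern character. For a morphism $f\colon B\to V$ of smooth projective varieties, put
\[
f_!(a)=f_*(a\cdot\Td T_B)\cdot(\Td T_V)^{-1},\qquad \int^F_Va=\int_Va\cdot\Td T_V .
\]
The rule $[f\colon B\to V]\mapsto f_!(1)$ defines a ring homomorphism $\Omega^*(V)\to N^*(V)$, compatible with pull-backs, push-forwards and Chern classes \cite{LM}. There is a similar map $MU^*(V)\to H^*(V,\QQ)$. We call either map the \textbf{character}. The character of $\xi\in\Omega^i(V)$ is $\bar\xi$ plus terms of codimension $i+3,i+6,\dots$

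\begin{defn}
The ring $A(V)\subset N^*(V)$ is the $\Zl$-span of the characters of elements of $\Omega^*(V)$. The series $\eta(x)=\frac12\log_F(x^2)$ defines the additive map
\[
\eta\colon K(V)_\QQ\to N^*(V),\qquad \eta(z)=\tfrac12s^F_2(z)+\tfrac14s^F_8(z)+\tfrac18s^F_{32}(z)+\cdots .
\]
\end{defn}
Thus $\eta(z)$ is $\ch_2(z)$ plus terms of higher codimension. We need the following result.

\begin{thm}[{\cite[Theorem 1.1]{Vishik}}]\label{thm:vishik}
Let $B^*$ be a theory obtained from $\Omega^*$ by change of coefficients. Restriction is a bijection between additive operations $\Omega^n\to B^m$ and families of homomorphisms $\Omega^n((\PP^\infty)^l)\to B^m((\PP^\infty)^l)$, $l\geq0$, which commute with pull-back along permutations of the factors, partial diagonals, partial Segre embeddings, partial point embeddings and partial projections.
\end{thm}

\begin{prop}\label{prop:eta}
\begin{enumerate}
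\item There is a power series $\Phi$ with coefficients in $\Zl$ such that $\eta(z)=\Phi(c_1^F(z),c_2^F(z),\dots)$ for all $z\in K(V)_\QQ$ with $\ch_1(z)=0$. If moreover $z\in K(V)$, then $\eta(z)\in A(V)$.
\item If $\dim V\leq10$ and $\xi\in\Omega^4(V)$, then $\eta(\xi^K)\in\bar\xi^{\,2}+2A(V)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S=x_1+_F\dots+_Fx_m$ and $S'=S(x_1^2,\dots,x_m^2)$. Since $S^2\equiv S'\pmod 2$, we have $S^2-_FS'=2w$ for a series $w$ over $\Zl$. Then
\begin{equation}\label{eq:cocycle}
\eta(S)-\sum_i\eta(x_i)=\tfrac12\log_F(2w)
\end{equation}
has coefficients in $\Zl$. It is symmetric, and compatible with setting $x_m=0$. So $\eta(z)-\eta(\det z)$ is a universal series over $\Zl$ in the classes $c_i^F(z)$. This proves (1).

We now compute \eqref{eq:cocycle} modulo $2$. We have $\log_F'\equiv1\pmod2$, and $a-_Fb\equiv(a-b)\log_F'(b)$ modulo $(a-b)^2$. Hence \eqref{eq:cocycle} is congruent to $\frac12(S^2-S')$. Writing $S=\sum c_MM$ as a sum of monomials, we get
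\begin{equation}\label{eq:delta}
\tfrac12(S^2-S')=\sum_{\{M,M'\},\ M\neq M'}c_Mc_{M'}MM'+\sum_M\binom{c_M}2M^2 .
\end{equation}
The partial derivatives of $F$ are congruent to $1$, so $F-x-y$ is a series in $x^2,y^2$ modulo $2$. Its terms then have degree $4,10,16,\dots$, and the first one is $x^2y^2$. Therefore
\[
S\equiv\sum_ix_i+\sum_{i<j}x_i^2x_j^2\pmod{2,\ \text{degree}\geq10}.
\]
Take $m=4$. Modulo $2$, the only monomial in \eqref{eq:delta} of degree $\leq10$ which can involve all four variables is $(x_1x_2x_3x_4)^2$. It occurs three times in the first sum. Its coefficient in the second sum is $\binom{-12}2=78$, because the quartic part of $S$ is $\frac12\big(\sum x_i^4-(\sum x_i)^4\big)$. Now $\eta\big(\prod_{i=1}^4(1-L_i)\big)$, for line bundles with $c_1^F(L_i)=x_i$, is the sum of the terms of $\eta(S)$ which involve all four variables. So this series has coefficients in $\Zl$, and
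\begin{equation}\label{eq:four}
\eta\Big(\prod_{i=1}^4(1-L_i)\Big)\equiv(x_1x_2x_3x_4)^2\pmod{2,\ \text{degree}\geq11}.
\end{equation}

Make $F$ and $\eta$ homogeneous with a variable $v$ of degree $-3$, and let $B^*$ be the corresponding theory with coefficients $\Zl[v]/(v^3)$. Then $\xi\mapsto\eta(\xi^K)$ is an additive operation $\Omega^4\to B^2\otimes\QQ$, and $\xi\mapsto v^2\xi^2$ is an additive operation $\Omega^4\to B^2/2$. The second depends only on $\bar\xi$.

On a product of projective spaces, $B^2$ is torsion-free, and $\xi^K$ is an integral combination of products $\prod_{i=1}^4(1-L_i)$. By \eqref{eq:four}, the first operation is integral on these spaces and reduces to the second. Theorem~\ref{thm:vishik} gives an additive operation $\Theta\colon\Omega^4\to B^2$ with these integral values. By the uniqueness in the same theorem, applied to $B^*\otimes\QQ$ and to $B^*/2$, the operation $\Theta$ induces both operations on every smooth variety. If $\dim V\leq10$, setting $v=1$ gives a well-defined map $B^2(V)\to A(V)$, which sends $v^2\xi^2$ to $\bar\xi^{\,2}$. This proves (2).
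\end{proof}

\subsection{Equivariant cobordism and specialization}\label{sec:equiv}
We write $MU_\Gamma^*$ for the complex cobordism of the Borel construction. Recall that $MU^*(B\Gamma)=MU^*[[a,b]]/([2]a,[2]b)$, where $a,b$ are the Chern classes of two non-trivial characters.

Let $v_1,v_2$ and $v_3=v_1+_Fv_2$ be the points of order two of $F$, and let $\mathfrak o$ be the ring of integers of $\QQ_2(v_1,v_2)$. We normalize the valuation by
\[
\val(2)=3,\qquad\text{so that}\quad\val(v_i)=1 .
\]
The law $F$ and the substitution $(a,b)\mapsto(v_1,v_2)$ define a ring homomorphism $\ev\colon MU^*(B\Gamma)\to\mathfrak o$. It sends the Euler class of $\sltwo$ to $\varepsilon\coloneqq v_1v_2v_3$, which has valuation $3$.

\begin{lem}\label{lem:snc}
Let $p\colon\mathcal B\to T$ be a projective $\Gamma$-invariant morphism from a smooth $\Gamma$-variety to a smooth connected curve, and let $B$ be a smooth fibre. Suppose that $p^{-1}(o)=\sum m_iB_i$ has normal crossings, with each $B_i$ smooth and $\Gamma$-stable. Put $B_I=\bigcap_{i\in I}B_i$. There are power series $F_I$ over $MU^*$ in the classes $c_1(\cO(B_i))$ such that
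\[
\int_Bc=\sum_{I\neq\emptyset}\int_{B_I}c\cdot F_I\qquad\text{for all }c\in MU^*_\Gamma(\mathcal B).
\]
\end{lem}
\begin{proof}
For the universal formal group law, write the formal sum of the $[m_i]x_i$ as $\sum_IF_I\prod_{i\in I}x_i$; cf.\ \cite[\S3.1]{LM}. Substitute for $x_i$ the Thom class of $B_i$. The result is the pull-back of the Thom class of $o$, in cobordism with supports in $p^{-1}(o)$. So both sides are the restriction of $p_*c$ to a point of $T$.
\end{proof}

Without a group action, the same formula holds for $\int^F$ and $c\in H^*(\mathcal B,\QQ)$, since the characters of cobordism classes span rational cohomology.

We will apply the lemma as follows. For $d\in\{0,1\}$, put $T_d=\mathbb A^1\setminus\{1-d\}$. A finite diagram of complex projective varieties is defined over a finitely generated $\overline\QQ[\lambda]$-algebra $R\subset\CC$. Since $\lambda$ is transcendental, we can choose a curve in $\operatorname{Spec}(R\otimes_{\overline\QQ}\CC)$, through the tautological point, on which $\lambda$ is not constant. So the diagram is the fibre, at a point over $\lambda$, of a diagram of flat projective families over a smooth connected curve $T$ which is finite over $T_d$. We call this a \textbf{model at $d$}, and we choose $o\in T$ over $d$.

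If some of the varieties are fibres of given families over $T_d$ defined over $\overline\QQ$, morphisms to them extend to those families after blowing up the source. By equivariant resolution \cite{Kollar}, smooth $\Gamma$-varieties have models as in Lemma~\ref{lem:snc}.

\section{Degeneration to elliptic tails}\label{sec:reduction}
\subsection{A quadric bundle}\label{sec:Q}
Let $f\in H^0(\PP^1,\cO(4))$ have zeros $0,1,\lambda,\infty$, and let $E$ be the elliptic curve $s^2=f(t)$, with origin over $\infty$. The square of a traceless $2\times2$ matrix is a scalar, so we can define
\[
Q=\big\{[x:w]\in\PP\big((\sltwo\otimes\cO(2))\oplus\cO\big)\ \big|\ x^2=fw^2\big\}\to\PP^1 .
\]
This is a smooth projective threefold with an action of $G$. It is a quadric surface bundle with a section, hence rational. The $\Gamma$-eigenvectors in $\sltwo$ are not nilpotent. So $\Gamma$ has exactly four fixed points, given by $x=0$ and $t\in\{0,1,\lambda,\infty\}$. The tangent representation at each of them is $\sltwo$.

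Put $X_g=Q^g$ and $X_g^\circ=\{w_1\cdots w_g\neq0\}$. Let $Y_g$ be a smooth projective model of $X_g^\circ\git G$. The variety of Theorem~\ref{thm:quotient} is $Y_5$.

\subsection{Reduction to Theorem \ref{thm:quotient}}
\begin{prop}\label{prop:reduction}
Let $C$ be very general of genus $g\geq5$. If a smooth projective model of $\SU_C(2,\cO)$ has a decomposition of the diagonal, then so does $Y_5$.
\end{prop}
\begin{proof}
\emph{Step 1: a smooth family.} Let $C_0$ be $\PP^1$ with $g$ copies of $E$ attached at their origins. Choose a smoothing $\mathcal C\to(T,0)$ over a smooth curve, whose image in $\overline{\mathcal M}_g$ lies on no proper closed subvariety defined over $\overline\QQ$. Its geometric generic fibre and $C$ are both base changes of the geometric generic curve over $\overline\QQ$. So the hypothesis holds for this fibre too.

Call a rank two bundle $\mathcal E$ on a fibre of $\mathcal C$ \emph{good} if its restriction to every irreducible component is semistable of degree zero. Suppose that $\mathcal E$ is good on $C_0$, and let $\mathcal F\subset\mathcal E$ have rank $r_0$ on $\PP^1$ and rank $r_i$ on the $i$-th tail. Comparing $\mathcal F$ with the subbundles that it generates on the components, we find
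\[
\chi(\mathcal F)\leq r_0-\sum_{i=1}^g\max(r_0,r_i)\leq-\tfrac12\Big((g-2)r_0+\sum_{i=1}^gr_i\Big).
\]
For $0\neq\mathcal F\neq\mathcal E$, equality holds only if $\mathcal F$ is a line subbundle of multidegree zero. Thus good bundles are semistable for the canonical polarization, and any semistable sheaf S-equivalent to a good bundle is good.

By \cite{Simpson}, good bundles with trivial determinant therefore have a quasi-projective moduli space $\mathcal M\to T$. It is a good quotient of a locally closed subscheme of a Quot scheme. This subscheme is smooth over $T$, since bundles on curves are unobstructed and the trace splits. By Luna's slice theorem \cite{Luna}, $\mathcal M$ is \'etale locally the product of $T$ with a variety. The functorial resolution $\mathcal U\to\mathcal M$ of \cite{Kollar} is hence smooth over $T$, and it resolves each fibre. Put $U=\mathcal U_0$.

\emph{Step 2: the special fibre.} A point $(t,x)\in X_1^\circ$ makes $\CC^2$ a module over the fibre of $E\to\PP^1$ at $t$, with $s$ acting as $x$. The Fourier--Mukai transform of this length two sheaf is a semistable bundle on $E$ with trivial determinant, whose fibre at the origin is $\CC^2$. Gluing $g$ such bundles to $\cO_{\PP^1}^2$ gives a morphism
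\[
X_g^\circ\git G\to\mathcal M_0 .
\]
It is birational. Indeed, a general good bundle restricts to $L_i\oplus L_i^{-1}$ on the $i$-th tail, with $L_i^2\not\simeq\cO$. It is determined by the $L_i$ and by $g$ decompositions of $\CC^2$ into two lines, up to $G$. These data are the eigenvalues and eigenlines of the $x_i$. So we may take $Y_g$ to be a compactification of $U$ with simple normal crossings boundary.

After a finite base change, the generic fibre of $\mathcal U$ has a decomposition of the diagonal, and $\mathcal U$ has a section near $0$. Put $k=\CC(U)$. Specialization of cycles \cite[\S20.3]{Fulton}, over the local ring of $\mathcal U$ along $U$, shows that the generic point equals a complex point in $\CH_0(U_k)$. Hence their difference in $\CH_0(Y_{g,k})$ is supported on the boundary.

\emph{Step 3: the boundary.} Let $D$ be a component of the boundary, and let $\hat k$ be the completion of $k$ along $D$. The generic point of $Y_g$ gives a quaternion algebra over $\hat k$, points $t_i\in\PP^1(\hat k)$, and elements $x_i$ of the algebra with $x_i^2=f(t_i)$. We trivialize $t_i^*\cO(2)$ over the valuation ring, so that the $x_i$ are integral.

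Suppose that the algebra is a division algebra. Then its integral elements form a ring, so the traces of all words in the $x_i$ are integral. These traces generate the invariants of $G$. So the valuation has a centre on $X_g^\circ\git G$, hence on $\mathcal M_0$, hence on $U$. This is absurd.

The algebra is therefore split, and the $\hat k$-point lifts to a resolution $\widetilde X_g\to Y_g$ of the rational map $X_g\dashrightarrow Y_g$. By properness, $\widetilde X_g\to Y_g$ has a rational section over $D$. Since $D$ is smooth, the image of $\CH_0(D_k)$ in $\CH_0(Y_{g,k})$ lies in that of $\CH_0(\widetilde X_{g,k})=\ZZ$. Together with Step 2, this shows that $Y_g$ has a decomposition of the diagonal.

Finally, forgetting factors gives a map $Y_g\dashrightarrow Y_5$, which we may assume to be a morphism. Setting $(t_i,x_i)=(0,0)$ for $i>5$ gives a smooth rational point on a birational model of its generic fibre. By the Lang--Nishimura lemma, $Y_g\to Y_5$ has a rational section. So it is surjective on $\CH_0$ over every field.
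\end{proof}

\section{A class supported over the Kummer variety}\label{sec:kummer}
From now on $g=5$. We write $X=X_5$ and $X^\circ=X_5^\circ$, and we identify $X^\Gamma$ with $\{0,1,\lambda,\infty\}^5$. The two subsets
\[
\Sigma_0=\{0,\lambda\}^5,\qquad\Sigma_1=\{1,\lambda\}^5
\]
have exactly one point in common.

\subsection{Two degenerations}
For $d\in\{0,1\}$, let $\mathcal P_d\to T_d$ be the blow-up of $\PP^1\times T_d$ at $(d,d)$. The sections $0,1,\infty$ and the diagonal, which we call $\lambda$, become disjoint. The fibre over $d$ has two components. The exceptional component $P_d$ meets the sections $d$ and $\lambda$, and misses the other two.

The sum of the four sections is the divisor of a section of the square of a line bundle. So the formulas of \S\ref{sec:Q} define families $\mathcal Q_d\to\mathcal P_d$ and $\mathcal E_d\to\mathcal P_d$, whose fibres over $\lambda\in T_d$ are $Q$ and $E$. The part $Q_d$ of $\mathcal Q_d$ over $P_d$ is a smooth projective threefold with two $\Gamma$-fixed points, $d$ and $\lambda$. Powers of these families are taken over $T_d$.

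\subsection{Geometry of the quotient}
Put $\cX=\mathcal Q_0^5$. Let $\cY'$ be its GIT quotient by $G$, relative to $\mathcal P_0^5$, for the linearization $\cO(1,2,4,8,16)$. It contains $\cX^\circ\git G$ as an open subset.

Consider a closed orbit in the semistable locus with non-trivial stabilizer. The stabilizer is reductive, so some point of the orbit is fixed by a non-trivial diagonal element. For each $i$, either $w_i\neq0$ and $x_i$ is diagonal, or $w_i=0$ and $x_i$ is strictly triangular. The whole diagonal torus then fixes the point. Its weight is proportional to $\sum_{w_i=0}\pm2^{i-1}$, and it must vanish. So all $w_i$ are non-zero.

The tuples $x_i=\operatorname{diag}(s_i,-s_i)$ have image
\[
\cS=\mathcal E_0^5/\pm1\ \subset\ \cX^\circ\git G,
\]
a family of Kummer varieties. We have shown that the quotient map is a $G$-torsor over $\cY'\setminus\cS$.

Let $\widetilde\cS$ be the quotient by $\pm1$ of the blow-up of $\mathcal E_0^5$ along the fixed sections $e\in X^\Gamma$, and let $\mathcal R_e\subset\widetilde\cS$ be the exceptional divisors. The odd functions form a line bundle $L$ on $\widetilde\cS$, with $L^2\simeq\cO(-\sum\mathcal R_e)$. The fibre $\widetilde S$ over $\lambda$ is a smooth connected fivefold. It contains the divisors $R_e\simeq\PP^4$, and $L|_{R_e}\simeq\cO(1)$.

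Let $\mathcal A$ be the coherent sheaf of algebras on $\cY'$ of $G$-equivariant maps to $2\times2$ matrices. Choose a projective resolution $\cY\to\cY'$ on which the pull-back of $\mathcal A$ modulo torsion is locally free. We take it to be an isomorphism over the smooth locus of $\cY'\setminus\cS$. Let $\cV$ be the traceless part of this sheaf of algebras on $\cY$. It is a bundle of rank three, and we set
\[
\kappa=\sum_{i=0}^3(-1)^i[\Lambda^i\cV]\in K(\cY),\qquad\ch(\kappa)=c_3(\cV^\vee)+\text{higher terms}.
\]
Let $\cY_e\subset\cY$ be the preimage of the section $e$ of $\mathcal P_0^5$. All choices in this subsection are made over $\overline\QQ$, so smooth total spaces have smooth fibres over $\lambda$. We take for $Y$ the fibre of $\cY$ over $\lambda$, and put $Y_e=Y\cap\cY_e$.

\begin{lem}\label{lem:support}
There are smooth varieties $\mathcal D_j$ of dimension $\dim\cY-1$, projective morphisms $i_j\colon\mathcal D_j\to\cY$ and $p_j\colon\mathcal D_j\to\widetilde\cS$ over $\mathcal P_0^5$, integers $m_j$, and classes $\omega_e\in K(\cY)$ supported on $\cY_e$, such that
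\[
\kappa=\sum_jm_j\,i_{j*}p_j^*(1-L)+\sum_e\omega_e .
\]
\end{lem}
\begin{proof}
The maps
\[
\Lambda^3\cV\to\cO,\quad u\wedge u'\wedge u''\mapsto\tr(uu'u''),\qquad
\Lambda^2\cV\to\cV,\quad u\wedge u'\mapsto[u,u'],
\]
are isomorphisms away from the preimage of $\cS$. Call their cokernels $\cO_{\mathcal D}$ and $\mathcal G$. Then $\kappa=[\cO_{\mathcal D}]-[\mathcal G]$.

Near a point of $\mathcal D\setminus\bigcup\cY_e$, some $x_i$ is invertible. Write $\cV=\cO x_i\oplus\cV'$, where $\cV'$ anticommutes with $x_i$. The commutator with $x_i$ is invertible on $\cV'$, and
\[
[u,u']=\tr(x_iuu')\,x_i^{-1}\qquad\text{for }u,u'\in\cV' .
\]
So $\mathcal G$ is a line bundle on $\mathcal D$ near this point, generated by $x_i$.

On $\mathcal D_{\mathrm{red}}$, the formula $u\mapsto\tr(ux_i)/2s_i$ identifies $\mathcal G$ with the pull-back of $L$. This identification is independent of $i$. Indeed, a traceless section of $\mathcal A$ takes diagonal values on diagonal tuples, and the formula returns its first entry.

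Hence, away from $\bigcup\cY_e$, we have $[\mathcal G]=L\cdot[\cO_{\mathcal D}]$ in the Grothendieck group of coherent sheaves on $\mathcal D_{\mathrm{red}}$. That group is generated by direct images of structure sheaves of resolutions of subvarieties. We choose the resolutions so that they map to $\widetilde\cS$, and we adjust their dimension by multiplying with projective spaces. The localization sequence provides the classes $\omega_e$.
\end{proof}

\subsection{The class $\kappa_0$}
The element $1+L$ is invertible after inverting $2$, and $1-L^2=\sum_e(1-\cO(-\mathcal R_e))$. So $\kappa$ is the sum of the classes
\[
\kappa_e=\omega_e+\sum_jm_j\,i_{j*}p_j^*\Big(\frac{1-\cO(-\mathcal R_e)}{1+L}\Big)\in K(\cY)[\tfrac12],
\]
and $\kappa_e$ vanishes on $\cY\setminus\cY_e$.

\begin{defn}
We set $\kappa_0=\sum_{e\in\Sigma_0}\kappa_e$. Choose a line in $R_e$ for each $e\in\Sigma_0$, and let $\ell\in\Omega^4(\widetilde S)$ be the sum of these $32$ lines. Put $\mu=\sum_jm_j\,i_{j*}p_j^*\ell\in\Omega^5(Y)$.
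\end{defn}

\begin{prop}\label{prop:kappa}
\begin{enumerate}
\item The restriction of $\kappa_0$ to $Y_e$ is that of $\kappa$ if $e\in\Sigma_0$, and is zero otherwise.
\item If an integral projective variety maps to the fibre of $\cY$ over $0$, then the pull-back of $\kappa_0$ to it is either zero or that of $\kappa$.
\item On $Y$ we have $\ch_i(\kappa_0)=0$ for $i\leq2$, and $\ch_3(\kappa_0)$ has integral degree on every $3$-cycle.
\item There is $\kappa'\in K(Y)$ with $\ch(16\kappa_0)=\ch(\mu^K+2\kappa')$ on $Y$.
\item The homology class of $\ell$ is divisible by $2$ in $H_2(\widetilde S,\ZZ)$.
\end{enumerate}
\end{prop}
\begin{proof}
The $\cY_e$ are disjoint, which gives (1). If a variety as in (2) meets no $\cY_e$ with $e\in\Sigma_0$, then $\kappa_0$ pulls back to zero. Otherwise it maps to $P_0^5$, because it is irreducible. It then misses all $\cY_e$ with $e\notin\Sigma_0$, which gives (2).

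For (3), extend a given cycle to a model at $0$. The degree of $\ch_i(\kappa_0)$ is constant in the family, and over $o$ we can apply (2) to each component.

On $R_e\simeq\PP^4$ we have
\[
\frac{16}{1+L}=8+4(1-L)+2(1-L)^2+(1-L)^3+\tfrac12(1-L)^4 ,
\]
with $(1-L)^3=-[\cO_{\mathrm{line}}]-3[\cO_{\mathrm{pt}}]$ and $(1-L)^4=[\cO_{\mathrm{pt}}]$. All points of $\widetilde S$ are numerically equivalent, so the point classes add up over $\Sigma_0$ to $-80[\cO_{\mathrm{pt}}]$. This gives (4).

For (5), let $\sigma\subset E$ be a closed geodesic through the two $2$-torsion points over $0$ and $\lambda$. It is stable under $-1$, with these two fixed points. Fix $e_4,e_5\in\{0,\lambda\}$. Remove small balls around the eight fixed points of the real torus $\sigma^3\times\{(e_4,e_5)\}$, and divide by $\pm1$. The result is a compact $3$-manifold in $\widetilde S$, bounded by eight copies of $\RR\PP^2$. Each copy is homotopic to a linear $\RR\PP^2\subset R_e$, which is homologous modulo $2$ to a complex line. Summing over $e_4,e_5$ shows that $\ell$ vanishes in $H_2(\widetilde S,\ZZ/2)$.
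\end{proof}

\section{Localization at the Klein group}\label{sec:J}
Choose a smooth projective $\Gamma$-variety $\widetilde X$ with morphisms
\[
X\xleftarrow{\ \pi\ }\widetilde X\xrightarrow{\ \rho\ }Y
\]
resolving the quotient map. Here $\rho$ is invariant, and $\pi$ is equivariant and an isomorphism over the stable locus. For $e\in X^\Gamma$ and $c\in MU^{2*}(Y)$, set
\[
J_e(c)=\ev\big((\pi_*\rho^*c)|_e\big)=\ev\int_{\widetilde X}\rho^*c\cdot\pi^*[e]\ \in\mathfrak o .
\]

Approximate $B\Gamma$ by the varieties $\big((\mathbb A^m\setminus0)/\pm1\big)^2$. Each factor is the complement of the zero section in $\cO_{\PP^{m-1}}(-2)$. So the algebraic cobordism of the product with $Y$ is $\Omega^*(Y)[a,b]/(a^m,b^m,[2]a,[2]b)$. Passing to the limit, we can write
\[
\rho_*\pi^*[e]=\sum_{i,j\geq0}\theta^e_{ij}\,a^ib^j,\qquad\theta^e_{ij}\in\Omega_{i+j}(Y).
\]
If we use the same symbols for cobordism classes and their characters, then
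\begin{equation}\label{eq:expansion}
J_e(c)=\sum_{i,j\geq0}v_1^iv_2^j\int_Y^Fc\cdot\theta^e_{ij}.
\end{equation}
Thus $J_e$ depends only on the character of $c$. It extends $\QQ$-linearly to $H^{2*}(Y,\QQ)$, and on algebraic classes it factors through $N^*(Y)$.

\begin{defn}
We set $J=\sum_{e\in\Sigma_1}(-1)^{|e|}J_e$, where $|e|$ is the number of coordinates of $e$ equal to $1$.
\end{defn}

\begin{prop}\label{prop:J}
\begin{enumerate}
\item If $c\in A(Y)$, then $\val J(c)\geq15$.
\item If $c\in MU^{2*}(Y)$, then $\val J(c)\geq15/2$.
\item Let $c\in N^*(Y)$ be $\ch_3(\kappa_0)$ plus terms of higher codimension. Suppose that $\int^F_Yc\cdot\theta\in\Zl$ for all $\theta\in A(Y)$. Then $\val J(c)=3$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) We may assume that $c=[B\to Y]$. Take smooth models at $1$ of $B$, $Y$ and $\widetilde X$. We choose the last one as in Lemma~\ref{lem:snc}, and so that it maps to $\mathcal Q_1^5$. The class $\rho^*c$ extends to this model. So does $\pi^*[e]$, because $\mathcal Q_1^5$ is smooth over $T_1$ along the section $e$.

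Apply Lemma~\ref{lem:snc}. Let $V$ be the $\Gamma$-orbit of a connected component of a stratum. If the image of $V$ contains a point of $\Sigma_1$, then it lies in $Q_1^5$, since the components of $V$ are irreducible. The other orbits do not contribute to $J$. Pushing forward from the first ones, we find $c'\in MU^*_\Gamma(Q_1^5)$ with
\[
J_e(c)=\ev(c'|_e)\qquad\text{for all }e\in\Sigma_1 .
\]
The fixed locus of $Q_1^5$ is $\Sigma_1$. By the localization formula \cite{tD}, the sum $\varepsilon^{-5}\sum_{e\in\Sigma_1}\ev(c''|_e)$ lies in $\mathfrak o$ for every class $c''$ on $Q_1^5$. Let $h_i$ be the pull-back of the class of the fixed point $1$ of the $i$-th factor. Since $2/\varepsilon\in\mathfrak o$, we may apply this to the $\mathfrak o$-linear combination
\[
c''=c'\cdot\prod_{i=1}^5\big(1-\tfrac2\varepsilon h_i\big).
\]
Its value at $e$ is $(-1)^{|e|}J_e(c)$. Hence $J(c)\in\varepsilon^5\mathfrak o$.

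(2) Let $\mathfrak h$ be the space of traceless Hermitian matrices, so that $\mathfrak h\oplus\mathfrak h\simeq\sltwo$. Choose an arc from $\lambda$ to $1$ in $\PP^1$, and a square root of $f$ along it. The points $(t,\sqrt{f(t)}\,u)$, with $t$ on the arc, $u\in\mathfrak h$ and $u^2=1$, define a $\Gamma$-map from the sphere $S^{\mathfrak h}=\mathfrak h\cup\{\infty\}$ to $Q$. It sends $0$ and $\infty$ to the fixed points $\lambda$ and $1$.

Pull back the external square of $\pi_*\rho^*c$ to $(S^{\mathfrak h})^{10}$. Take the alternating sum of its pull-backs under the $2^{10}$ maps which collapse some of the factors to $\infty$. This sum comes from the reduced cobordism of the smash product, which is the Thom space of $\sltwo^{\oplus5}$. So its restriction to the origin is a multiple of the Euler class. This restriction evaluates to $J(c)^2$, hence $J(c)^2\in\varepsilon^5\mathfrak o$.

(3) In \eqref{eq:expansion}, the terms with $i+j<3$ vanish, and those with $i+j>3$ have valuation at least $4$. So $J_e(c)$ is determined, up to valuation $\geq4$, by the cubic form
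\[
q_e(a,b)=\sum_{i+j=3}\deg\big(\ch_3(\kappa_0)\cdot\bar\theta^e_{ij}\big)\,a^ib^j\in\mathbb F_2[a,b].
\]
By Proposition~\ref{prop:kappa}(3), this form depends only on the classes of the $\bar\theta^e_{ij}$ in $\CH_3(Y)/2$. These are coefficients of $\rho_*\pi^*[e]$ in $\CH^*_\Gamma(Y)/2=(\CH^*(Y)/2)[a,b]$. The class $\rho_*\pi^*[e]$ vanishes on $Y\setminus Y_e$, so its coefficients are represented by cycles on $Y_e$. By Proposition~\ref{prop:kappa}(1), $q_e=0$ for $e\notin\Sigma_0$, and
\[
q_e=\big(\pi_*\rho^*c_3(\cV)\big)|_e\qquad\text{for }e\in\Sigma_0 .
\]
Over the stable locus, $\rho^*\cV$ is equivariantly isomorphic to $\sltwo\otimes\cO$. The non-stable points of $X^\circ$ are the tuples with a common eigenvector. They form a subset of dimension $1+2\cdot5=11$, hence of codimension $4$. So $\pi_*\rho^*c_3(\cV)=c_3(\sltwo)$ in $\CH^3_\Gamma(X^\circ)$, and $q_e=ab(a+b)$ for $e\in\Sigma_0$. As $\Sigma_0\cap\Sigma_1$ is a single point, $\val(J(c)-\varepsilon)\geq4$.
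\end{proof}

\section{Proof of the main results}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:quotient}]
Suppose that $Y$ has a decomposition of the diagonal, and take $W,\varphi,\psi$ as in Lemma~\ref{lem:W}. Then $\dim W=10$. Represent $\varphi$ and $\psi$ by integral combinations of smooth projective $11$-folds mapping to $W\times Y$. By pull-back and push-forward they act on $K$-theory and on cobordism. We write $\psi_!$ for the action on characters. Set
\[
z=\varphi(\kappa_0)\in K(W)[\tfrac12],\qquad c=\psi_!\,\eta(z)\in N^*(Y).
\]
By Riemann--Roch and Proposition~\ref{prop:kappa}(3), we have $\ch_0(z)=\ch_1(z)=0$ and $\ch_2(z)=\varphi(\ch_3(\kappa_0))$. So $c$ is $\ch_3(\kappa_0)$ plus terms of higher codimension.

\emph{Step 1: $\val J(c)=3$.} By Proposition~\ref{prop:J}(3) and the projection formula, it suffices to show that
\begin{equation}\label{eq:integral}
\int_B^F\eta(z)\in\Zl
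\end{equation}
for every smooth projective $B$ mapping to $W$.

Take smooth models at $0$ of $W$, of $B$, and of the $11$-folds representing $\varphi$. Call them $\mathcal W$, $\mathcal B$ and $\mathcal Z_j$. We may assume that $\mathcal B$ is as in Lemma~\ref{lem:snc} and maps to $\mathcal W$, and that each $\mathcal Z_j$ maps to $\mathcal W$ and to $\cY$. The formula defining $z$ then extends it to a class $\tilde z\in K(\mathcal W)[\frac12]$.

Let $B_I$ be a stratum of the fibre of $\mathcal B$ over $o$. By derived base change, $\tilde z|_{B_I}$ is an integral combination of the direct images of the classes
\[
\kappa_0\cdot\sum_i(-1)^i\big[\mathcal Tor_i^{\mathcal W}(\cO_{B_I},\cO_{\mathcal Z_j})\big]
\]
on $B_I\times_{\mathcal W}\mathcal Z_j$. The alternating sum is an integral combination of structure sheaves of integral subvarieties. Each of these maps to the fibre of $\cY$ over $0$. By Proposition~\ref{prop:kappa}(2), $\tilde z|_{B_I}$ therefore lies in the image of $K(B_I)$. Now Proposition~\ref{prop:eta}(1) and Lemma~\ref{lem:snc} give
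\[
\int_B^F\eta(z)=\int_B^F\Phi(c^F(\tilde z))=\sum_I\int_{B_I}^F\Phi(c^F(\tilde z))\cdot F_I\in\Zl ,
\]
which is \eqref{eq:integral}.

\emph{Step 2: reduction to a square.} Put $\xi=\varphi(\mu)\in\Omega^4(W)$ and $z'=\varphi(\kappa')\in K(W)$. By Proposition~\ref{prop:kappa}(4), $\ch(16z)=\ch(\xi^K+2z')$. In particular $\ch_1(z')=0$. The two parts of Proposition~\ref{prop:eta} give $16\,\eta(z)\in\bar\xi^{\,2}+2A(W)$. Hence
\[
16c\in\psi_!(\bar\xi^{\,2})+2A(Y).
\]
By Step 1, $\val J(16c)=15$. By Proposition~\ref{prop:J}(1), $\val J\geq18$ on $2A(Y)$. Therefore
\begin{equation}\label{eq:fifteen}
\val J\big(\psi_!(\bar\xi^{\,2})\big)=15 .
\end{equation}

\emph{Step 3: the square is too divisible.} We work in singular cohomology. A class in $H^{16}(W,\ZZ)=H_4(W,\ZZ)$ is represented by a stably complex $4$-manifold, and it equals the character of that manifold for degree reasons. In the same way, the class of an algebraic $2$-cycle lies in $A(W)$. By Proposition~\ref{prop:J}, for $u\in H^{16}(W,\ZZ)$ we have
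\begin{equation}\label{eq:bounds}
\val J(\psi_!u)\geq\tfrac{15}2,\qquad\text{and}\qquad\val J(\psi_!u)\geq15\ \text{ if $u$ is algebraic.}
\end{equation}

By construction, $\bar\xi=\gamma(\bar\ell)$ for an algebraic correspondence $\gamma$ from $\widetilde S$ to $W$. By Proposition~\ref{prop:kappa}(5), $\bar\ell=2\alpha$ with $\alpha\in H^8(\widetilde S,\ZZ)$. So $\bar\xi^{\,2}=4\gamma(\alpha)^2$. Modulo $2$, the square $\gamma(\alpha)^2$ equals $Sq^8\gamma(\alpha)$. It is the part of degree $16$ of
\[
Sq(\gamma(\alpha))=\operatorname{pr}_{W*}\big(Sq(\gamma)\cdot c(T_{\widetilde S})^{-1}\cdot Sq(\alpha)\big).
\]
The class $Sq(\gamma)\cdot c(T_{\widetilde S})^{-1}$ is algebraic, as Steenrod squares preserve algebraic classes. Moreover $Sq(\alpha)=\alpha+Sq^2\alpha$, and $Sq^2\alpha$ is a multiple of the class of a point. Hence
\[
\gamma(\alpha)^2=\gamma'(\alpha)+u_1+2u_2,
\]
where $\gamma'$ is an algebraic correspondence, $u_1$ is algebraic, and $u_2$ is integral. It follows that
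\[
\bar\xi^{\,2}=2\gamma'(\bar\ell)+4u_1+8u_2 .
\]
By \eqref{eq:bounds}, the three terms contribute to $J\circ\psi_!$ with valuation at least $18$, $21$ and $9+\frac{15}2$. This contradicts \eqref{eq:fifteen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem~\ref{thm:quotient} with Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\gcd(r,\deg\mathcal L)=2$, then $\SU_C(r,\mathcal L)$ is birational to the product of $\SU_C(2,\cO)$ with an affine space; this is the fixed determinant form of \cite[Theorem 1.1]{KS}. The Higgs moduli space is birational to the cotangent bundle of the stable locus of $\SU_C(2,\cO)$. This gives A and B.

For C, let $M$ be a smooth projective model of $\SU_C(2,\cO)$, and let $\delta\in\CH_0(M_{\CC(M)})$ be the generic point minus a complex point. By Theorem~\ref{thm:main}, $\delta\neq0$. The Hecke correspondence is a projective bundle over the rational variety $\SU_C(2,\cO(p))$, for $p\in C$, and its generic fibre over $M$ is a conic. So $2\delta=0$. The degree of any dominant map $\PP^{3g-3}\dashrightarrow M$ also kills $\delta$, and is therefore even.
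\end{proof}

\begin{rmk}\label{rmk:low}
The constructions of \S\ref{sec:kummer} also make sense for $g=3,4$, and $\xi$ then has codimension $g-1$. What fails is Proposition~\ref{prop:eta}(2). For a product of two or three factors, the left-hand side of \eqref{eq:four} begins modulo $2$ with $x_1x_2$ or with $x_1x_2x_3(x_1x_2+x_1x_3+x_2x_3)$. Neither is a square, so Step 3 has no counterpart. We make no claim in these two genera.
\end{rmk}

\end{document}
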